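\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{obs}[theorem]{Observation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Mo}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\Wh}{\operatorname{Wh}}

\title{Angle-valued Morse maps with a bounded number of critical points on closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $N$ a closed arithmetic hyperbolic manifold of simplest type and of odd dimension $n\ge 10^5$, we find a finite cover $M$ and a map $M\to\mathbb S^1$ all of whose finite cyclic covers carry Morse functions, angle-valued as well as real-valued, with a number of critical points bounded independently of the degree. In particular, in these dimensions infinitely many closed hyperbolic manifolds can be built from a fixed number of handles, as happens in dimension three. The proof combines Chen's recent vanishing theorem for $L^2$-Betti numbers over all fields with two results established here. The first produces, by a percolation argument on the sphere at infinity, a cohomology class with finitely presented kernel. The second converts the vanishing of Novikov homology over every field into a bound on the number of handles.
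\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The starting point of this paper is \cite{B}, where Burghelea attaches to an angle-valued map $f:M\to\mathbb S^1$ and a field $\kappa$ configurations $\delta^f_r$ refining the Novikov--Betti numbers. Their points record critical values, so they are obstructions to $f$ being a fibration. When they are all empty, the Betti numbers over $\kappa$ of the finite cyclic covers of $M$ are governed by the Jordan cells and stay bounded. Here we go in the opposite direction, from the vanishing of Novikov homology over fields to the existence of maps with few critical points, and we do this for closed hyperbolic manifolds.

Every closed hyperbolic $3$-manifold has a finite cover which fibers over the circle \cite{Ag13}, and the same is conjectured in all odd dimensions \cite[Conjecture 4.8]{Ki25}. Above dimension three, fibered hyperbolic manifolds are known only in dimensions $5$ and $7$ \cite{IMM,Gu}, and all of them have cusps.

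A fibration has a striking consequence: its cyclic covers have unbounded volume, but carry Morse functions with boundedly many critical points. Gromov asked how the least number of critical points behaves along sequences of finite covers, cf.\ \cite{Pa}. For a closed hyperbolic manifold of even dimension it grows linearly, by the Gauss--Bonnet theorem. In odd dimensions it is known to tend to infinity with the injectivity radius \cite{AD} and to stay bounded along certain \emph{branched} covers \cite[Proposition 2.2]{MTW}. To my knowledge, no closed hyperbolic manifold of dimension above three was known to have a sequence of covers along which it grows even sublinearly.

The strategy of \cite{Ki25} for producing fibrations meets three difficulties.
\begin{itemize}
\item The Novikov homology has to vanish over every field. This can now be arranged, by a theorem of Chen \cite{Ch} together with \cite{Ki20,Fi,FIK}.
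\item The kernel of the map to $\Z$ has to be finitely presented. Homology does not detect this. In high dimensions it was achieved in \cite{IMN} for certain hyperbolic groups, which are not lattices.
\item Vanishing over every field does not imply vanishing over $\Z$. The polynomial $2t^2-5t+2$ is nonzero modulo every prime, but it is invertible neither in $\Z((t))$ nor in $\Z((t^{-1}))$.
\end{itemize}
In high dimensions we remove the second difficulty, and we show that the third costs only a bounded number of critical points.

To state the results we fix some notation. For $M$ a closed connected smooth manifold and $\xi\in H^1(M;\Z)$ a primitive class, regarded as an epimorphism $\pi_1M\to\Z$, we write:
\begin{itemize}
\item[--] $M_m$ for the cover with fundamental group $\xi^{-1}(m\Z)$, and $\xi_m$ for the class $\xi/m$ on $M_m$;
\item[--] $\Mo(M,\xi)$ for the least number of critical points of a Morse map $M\to\mathbb S^1$ in the class $\xi$;
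\item[--] $\Mo(M)$ for the least number of critical points of a Morse function $M\to\R$.
\end{itemize}
The other terms are recalled in section \ref{S2}.

\begin{theorem}[Bounded number of critical points]\label{T1}
Let $N$ be a closed arithmetic hyperbolic manifold of simplest type, of odd dimension $n\ge10^5$. There are a finite cover $M$ of $N$, a primitive class $\xi\in H^1(M;\Z)$ and a constant $C$ such that for all $m\ge1$
\[
\Mo(M_m,\xi_m)\le C\qquad\text{and}\qquad\Mo(M_m)\le C .
\]
\end{theorem}

Virtual fibering is the statement $\Mo(M,\xi)=0$, and this is not proved here. The bound $10^5$ has not been optimized. Theorem \ref{T1} uses the preprint \cite{Ch}, in the form of Theorem \ref{Chen} below. The next two theorems do not depend on it.

\begin{theorem}[Fundamental group]\label{T2}
Every closed arithmetic hyperbolic manifold of simplest type and of dimension $n\ge10^5$ has a finite cover $M$ with a nonzero class $\xi\in H^1(M;\Z)$ such that $\pm\xi\in\Sigma^2(\pi_1M)$. In particular $\ker\xi$ is finitely presented.
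\end{theorem}

The class is dual to a sparse random family of totally geodesic hypersurfaces. Classes dual to such hypersurfaces go back to Millson \cite{Mi}, and orienting walls in order to obtain finiteness properties is the idea of \cite{JNW}. The mechanism of the proof is akin to the percolation of thick points of log-correlated fields in high dimensions, found by Ding, Gwynne and Zhuang \cite{DGZ}. We need surfaces instead of paths, and we need them near every point of a periodic field.

\begin{theorem}[From fields to handles]\label{T3}
Let $M$ be a closed aspherical smooth manifold of dimension $n\ge6$ and let $\xi\in H^1(M;\Z)$ be primitive, with kernel $K$. Suppose that:
\begin{enumerate}
\item $K$ is finitely presented and its Whitehead group $\Wh(K)$ vanishes;
\item $\xi$ and $-\xi$ are $\kappa$-acyclic for every prime field $\kappa$.
\end{enumerate}
Then $\Mo(M_m,\xi_m)$ and $\Mo(M_m)$ are bounded independently of $m$.
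\end{theorem}

The closest earlier result is due to Pajitnov \cite{Pa}, who found the asymptotics of $\Mo(M_m)$ for generic $\xi$ when $\pi_1M$ is free abelian. The passage from fields to $\Z$ is in the spirit of the Forster--Swan bound for the number of generators of a module.

\begin{obs}\label{O}
For every odd $n\ge10^5$ there is a number $C$ such that infinitely many pairwise non homotopy equivalent closed hyperbolic $n$-manifolds have handle decompositions with at most $C$ handles. For even $n\ge4$ there is no such number.
\end{obs}

Closed hyperbolic $4$-manifolds with boundedly many handles of index $1$ and $3$ were constructed in \cite{BM}.

\section{Preparatory material}\label{S2}

In the first three paragraphs $M$ is a closed aspherical smooth manifold, $G=\pi_1M$, and $C_*$ is the chain complex of the universal cover $\widetilde M$ for a triangulation of $M$. It is a finite based free complex over $\Z G$.

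\medskip
\noindent{\bf Novikov homology}

Let $R$ be a commutative ring and $0\ne\xi\in H^1(G;\R)$. The Novikov ring $\widehat{RG}_\xi$ consists of the formal sums $\sum r_gg$ having finitely many nonzero terms in each set $\{\xi\le c\}$. We call $\xi$ \emph{$R$-acyclic} if $\widehat{RG}_\xi\otimes_{\Z G}C_*$ is acyclic. For $R$ a field and $\xi$ integral, this implies that the configurations of \cite{B} are empty.

\begin{obs}\label{Nov}\
\begin{enumerate}
\item The $R$-acyclic classes form an open cone, and they remain $R$-acyclic on subgroups of finite index.
\item A $\Q$-acyclic class is $\Z[1/D]$-acyclic for some integer $D\ge1$.
\item A $\Z[1/D]$-acyclic class is $\F_p$-acyclic for every prime $p\nmid D$.
\end{enumerate}
\end{obs}

\begin{proof}
The class $\xi$ is $R$-acyclic if and only if $R\otimes C_*$ has an $RG$-linear endomorphism $h$ of degree one such that the matrix entries of $1-\partial h-h\partial$ are supported in $\{\xi>0\}$. Indeed, such an $h$ is obtained by truncating a contraction. Conversely, given $h$, the null-homotopic map $\partial h+h\partial$ is invertible over $\widehat{RG}_\xi$ by the geometric series. Since $h$ involves finitely many group elements and coefficients, this gives openness and items 2 and 3. For $H\subset G$ of finite index one has $\widehat{RG}_\xi=\widehat{RH}_\xi\otimes_{RH}RG$, so the two Novikov complexes coincide.
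\end{proof}

By the theorems of Bieri--Renz and Sikorav, cf.\ \cite{BR} and \cite[Theorems 1.10 and 1.12]{Ki25}, if $\xi$ is integral and $\pm\xi$ are $R$-acyclic, then $K=\ker\xi$ is of type $FP_\infty$ over $R$. Having finite cohomological dimension, $K$ is then of type $FP$ over $R$: the module $R$ has a finite resolution by finitely generated projective $RK$-modules.

\medskip
\noindent{\bf The invariant $\Sigma^2$}

For $\xi\ne0$ let $F:\widetilde M\to\R$ be any function at bounded distance from a continuous function $F_0$ satisfying $F_0(gx)=F_0(x)+\xi(g)$. One says that $\xi\in\Sigma^2(G)$ if there is a constant $c$ such that, for all $t$ and for $i=0,1$, every map $S^i\to\{F\ge t\}$ extends to a map $D^{i+1}\to\{F\ge t-c\}$. This condition is unchanged on passing to a subgroup of finite index. By Renz \cite{Re}, $\Sigma^2(G)$ is an open cone, and an integral class $\xi$ has finitely presented kernel if and only if $\pm\xi\in\Sigma^2(G)$.

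\medskip
\noindent{\bf RFRS groups}

The RFRS property of Agol \cite{Ag08} passes to subgroups. For $G$ an RFRS group and $\kappa$ a field, $\kappa G$ embeds in its Hughes-free division ring $\mathcal D_{\kappa G}$. We use these notions only through the following two theorems.

\begin{theorem}[Chen {\cite[Theorem 1.1]{Ch}}]\label{Chen}
If $M$ is closed hyperbolic of odd dimension and $G$ is RFRS, then $\mathcal D_{\kappa G}\otimes_{\Z G}C_*$ is acyclic for every field $\kappa$.
\end{theorem}

\begin{theorem}[Kielak {\cite[\S5]{Ki20}} for $\Q$, Fisher {\cite[\S5]{Fi}} in general]\label{KF}
Suppose that $G$ is RFRS and $\mathcal D_{\kappa G}\otimes_{\Z G}C_*$ is acyclic. There are a subgroup $H\subset G$ of finite index and an open set $U=-U\subset H^1(H;\R)$ of $\kappa$-acyclic classes whose closure contains the image of $H^1(G;\R)$.
\end{theorem}

\noindent{\bf Arithmetic manifolds and their hyperplanes}

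Let $k\subset\R$ be a totally real number field with ring of integers $\mathcal O$. Let $q$ be a quadratic form on $k^{n+1}$ of signature $(n,1)$ which is definite at all other embeddings of $k$. Write $X$ for the hyperbolic $n$-space of $q$ and $\mathcal G=SO_0(q,\R)$. A hyperbolic manifold is \emph{arithmetic of simplest type} if its fundamental group is commensurable with some $SO(q,\mathcal O)$. If it is closed, its fundamental group has a subgroup of finite index which embeds in a right-angled Coxeter group \cite{BHW}, and hence one which is RFRS \cite{Ag08}.

Let $\Gamma\subset\mathcal G\cap SO(q,\mathcal O)$ be a torsion-free cocompact lattice, $n\ge3$. A hyperplane of $X$ is \emph{rational} if it is orthogonal to a vector of $\mathcal O^{n+1}$. Rational hyperplanes are dense and each $\Gamma$-orbit of them is locally finite, so there are infinitely many orbits $\cP_1,\cP_2,\dots$. Let $\mu$ be a $\mathcal G$-invariant measure on the space of hyperplanes.

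\begin{proposition}\label{Equi}
Consider finitely many compact sets $\Omega$ of hyperplanes with $\mu(\partial\Omega)=0<\mu(\Omega)$. There are an orbit $\cP$ and a number $\Delta\ge1$ such that, for all these $\Omega$ and all $g\in\mathcal G$,
\[
\tfrac12\Delta\,\mu(\Omega)\le\#(\cP\cap g\Omega)\le2\Delta\,\mu(\Omega).
\]
\end{proposition}

\begin{proof}
The orbits $\cP_i$ give distinct closed orbits in $\Gamma\backslash\mathcal G$ of the maximal connected subgroup $SO_0(n-1,1)$. By the theorem of Mozes and Shah \cite{MS} these become equidistributed. Equivalently, the counting measures of the $\cP_i$, divided by suitable numbers $\Delta_i\to\infty$, converge weakly to $\mu$. Enclosing the indicator function of $\Omega$ between continuous functions, one gets $\#(\cP_i\cap g\Omega)/\Delta_i\to\mu(\Omega)$ uniformly for $g$ in compact sets. The left side depends only on $\Gamma g$, and $\Gamma\backslash\mathcal G$ is compact.
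\end{proof}

\noindent{\bf Dominated complexes}

All chain complexes are bounded complexes of projective modules. The \emph{rank} of a finite free complex is the sum of the ranks of its modules. A complex $E$ is \emph{$r$-dominated} if there are a free complex $B$ of rank at most $r$ and chain maps $i:E\to B$, $p:B\to E$ with $pi\simeq1$.

\begin{obs}\label{Dom}
If $E$ is $r$-dominated and $E'$ is $r'$-dominated, the cone of any chain map $f:E\to E'$ is $(r+r')$-dominated.
\end{obs}

Indeed, put $g=i'fp:B\to B'$. The homotopies $gi\simeq i'f$ and $p'g\simeq fp$ give chain maps $\cone f\to\cone g\to\cone f$. Their composition is a homotopy equivalence by the five lemma.

\section{The class $\xi$ and the map $\varphi$}\label{S3}

In this section and the next, $n\ge10^5$, $d=n-1$, and $\Gamma$ is as above. We construct a random class $\xi$ on a congruence subgroup of $\Gamma$, together with a random map $\varphi$ which tries to push a $2$-skeleton of $X$ upwards with respect to $\xi$.

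\subsection{The class $\xi$}

We use the upper half-space model $X=\R^d\times\R_{>0}$, with coordinates $(x,y)$. A hyperplane whose boundary misses $\infty$ is a hemisphere, with a center $c\in\R^d$ and a radius $r$. A point is \emph{under} it if it lies in the open half-ball which it bounds. The invariant measure is $\mu=r^{-d-1}\,dr\,dc$, where $dc$ is normalized to give the unit ball volume one. Put
\[
\Omega_b=\{1\le r\le2,\ |c|\le b\},\qquad\Omega'=\{1\le r\le100,\ |c|\le1.02\,r\},
\]
so that $\mu(\Omega_b)=b^d(1-2^{-d})/d$ and $\mu(\Omega')=1.02^d\log100$. We fix the following data.
\begin{itemize}
\item An orbit $\cP$ and a number $\Delta$ given by Proposition \ref{Equi} for $\Omega_{1.1}$, $\Omega_{1.09}$ and $\Omega'$. The estimates apply in particular to the images of these sets under translations and dilations. We place $\infty$ off the boundaries of all members of $\cP$.
\item The set $\mathcal V=\pm\Gamma w_0$, where $w_0\in\mathcal O^{n+1}$ is normal to a member of $\cP$. Each member of $\cP$ has exactly two normals in $\mathcal V$.
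\item The largest number $\Lambda$ of members of $\cP$ which meet a closed unit ball of $X$, and the numbers
\[
\rho=1.05^{-d}/\Delta,\qquad\varepsilon=1/(36\Lambda),\qquad\eta=10^{-4}.
\]
\item A $\Gamma$-invariant triangulation of $X$ with simplices of diameter less than $10^{-5}$. Its $2$-skeleton is denoted by $Y$.
\end{itemize}
The construction depends on an integer $J$, which is always assumed to be sufficiently large. The constants $c_1,c_2,\dots$ may depend on the above data, but not on $J$.

Let $\Gamma_L\subset\Gamma$ be the principal congruence subgroup of level $L\in\mathbb N$.

\begin{obs}\label{Level}
There is a level $L$ with $[\Gamma:\Gamma_L]\le e^{c_1J}$ such that distinct vectors of $\mathcal V$ whose hyperplanes meet a common ball of radius $6J$ lie in distinct $\Gamma_L$-orbits.
\end{obs}

\begin{proof}
Since $\Gamma_L$ is normal, we may assume that the center of the ball lies in a fixed compact set. The coordinates of the two vectors are then $O(e^{6J})$. Their other Galois conjugates are bounded, because $q$ is constant on $\mathcal V$ and definite at the other embeddings. A nonzero element of $L\mathcal O$ has a conjugate of absolute value at least $L$. Hence some $L=O(e^{6J})$ suffices, and the index is at most $L^{[k:\Q](n+1)^2}$.
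\end{proof}

A \emph{labelling} is an odd $\Gamma_L$-invariant function $\ell:\mathcal V\to\{0,\pm1\}$. We choose it at random: independently for each pair of opposite orbits, its value on one of the two is $1$, $-1$, $0$ with probabilities $\rho$, $\rho$, $1-2\rho$. For $P\in\cP$ put $\ell(P)=\ell(w)$, where $w\in\mathcal V$ is the normal pointing into the half-ball. We call $P$ \emph{positive} if $\ell(P)=1$ and \emph{negative} if $\ell(P)=-1$. By Observation \ref{Level}, the labels of the hyperplanes meeting a ball of radius $6J$ are independent.

Fix a point $z_0$ on no member of $\cP$, let $1_P$ be the indicator function of the points under $P$, and put
\[
F(z)=\sum_{P\in\cP}\ell(P)\,\bigl(1_P(z)-1_P(z_0)\bigr).
\]
Off the hyperplanes, $F(z')-F(z)$ is the signed number of labelled hyperplanes crossed on the way from $z$ to $z'$, and this is $\Gamma_L$-invariant. So $\xi(\gamma)=F(\gamma z_0)$ is a homomorphism $\Gamma_L\to\Z$. Moreover
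\begin{equation}\label{Lip}
|F(z)-F(z')|\le\Lambda\,(1+\dist(z,z')),
\end{equation}
so $F$ can be used in the definition of $\Sigma^2$.

\subsection{The map $\varphi$}

Let $Y_j$ be the $40j$-th barycentric subdivision of $Y$. A triangle of $Y_j$ consists of $6^{40}$ triangles of $Y_{j+1}$, and under any affine map their diameters are at most $(2/3)^{40}<10^{-7}$ times its own. Let $\bar y:Y\to\R_{>0}$ be affine on simplices and equal to $y$ at the vertices. Put
\[
I=\lceil\varepsilon J\rceil,\qquad\delta=100^{-I}.
\]
Given a labelling, we define maps $h_j:Y\to\R^d$ for $I\le j\le J$.
\begin{enumerate}
\item For each vertex $v$ of $Y$ choose a \emph{shift} $u(v)$ uniformly in $\delta\Z^d\cap[0,1)^d$. Put $h_I(v)=x(v)+y(v)u(v)$ and extend affinely over the simplices of $Y$.
\item Let $j>I$, let $v$ be a vertex of $Y_j$ and put $s=\bar y(v)100^{-j}$. A \emph{candidate} for $v$ is a positive hyperplane with
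\[
s\le r\le2s,\qquad|c-h_{j-1}(v)|\le1.1\,s .
\]
Choose a candidate uniformly and let $h_j(v)$ be its center. If there is none, put $h_j(v)=h_{j-1}(v)$. Extend affinely over the simplices of $Y_j$.
\end{enumerate}
All shifts and choices are made independently, and together they form a \emph{run}. Finally put
\[
\varphi:Y\to X,\qquad\varphi(z)=\bigl(h_J(z),\ \bar y(z)100^{-J}\bigr).
\]

Fix a triangle $\sigma$ of $Y$. Let $s_0$ be the least height of its vertices and $s_j=100^{-j}s_0$. On $\sigma$ one has $s_0\le\bar y\le(1+\eta)s_0$, hence $|h_j-h_{j-1}|\le1.1(1+\eta)s_j$ and
\begin{equation}\label{Move}
|h_{j'}-h_j|\le0.012\,s_j\qquad(I\le j\le j'\le J).
\end{equation}
For each triangle $\tau\subset\sigma$ of $Y_{j+1}$ one also has
\begin{equation}\label{Mesh}
\diam h_j(\tau)\le\eta\,s_{j+1}\qquad(I\le j\le J).
\end{equation}
For $j=I$ this holds because $\diam h_I(\sigma)\le3\sqrt d\,s_0$ and $I$ is large. If it holds for $j-1$, then $h_j$ maps each triangle of $Y_j$ in $\sigma$ to a set of diameter at most $3s_j$, and $3\cdot10^{-7}s_j\le\eta s_{j+1}$.

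We say that a hyperplane has \emph{generation $j$} (relative to $\sigma$) if $s_j\le r<s_{j-1}$. At step $j$ the candidates for vertices in $\sigma$ have generation $j$. For $I<j\le J$ and $\tau\subset\sigma$ a triangle of $Y_j$ we make the following definitions.
\begin{itemize}
\item $\tau$ is \emph{covered} if its three vertices have candidates at step $j$ and their images under $h_j$ are at mutual distances at most $\frac53s_j$.
\item $\nu_j(\tau)$ is the number of negative hyperplanes of generation $j$ which satisfy $|c-h_j(v)|\le1.02\,r$ for some vertex $v\in\tau$ of $Y_{j+1}$.
\item The \emph{cost} $Z_j(\tau)$ is $\nu_j(\tau)$ if $\tau$ is covered, and $\nu_j(\tau)+1$ otherwise.
\end{itemize}
A \emph{chain} in $\sigma$ is a sequence $\sigma\supset\tau_{I+1}\supset\dots\supset\tau_J$ with $\tau_j$ a triangle of $Y_j$. We say that $\sigma$ \emph{fails} if $\sum_jZ_j(\tau_j)\ge J/4$ for some chain.

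\begin{obs}\label{Local}
Whether $\sigma$ fails depends only on the shifts and choices made at points of $\sigma$, and on the labels of the hyperplanes of generations $I+1,\dots,J$ with centers within $2s_I$ of $h_I(\sigma)$. Whatever the shifts are, these hyperplanes meet the ball of radius $6J$ about any vertex of $\sigma$.
\end{obs}

The first statement follows from (\ref{Move}). For the second, the top $(c,r)$ of such a hemisphere is within $c_2+J\log100$ of $\sigma$.

\begin{proposition}\label{Push}
If for a given labelling there is a run in which no triangle fails, then $\xi\ne0$ and $\xi\in\Sigma^2(\Gamma_L)$.
\end{proposition}

\begin{proof}
We first show that $F\circ\varphi\ge F+J/2$. Let $z\in\sigma$, choose a chain with $z\in\tau_J$, and put $z'=(h_J(z),s_I)$. This point lies vertically above $\varphi(z)$. Hence $F(\varphi(z))-F(z')$ is the sum of the labels of the hemispheres which have $\varphi(z)$, but not $z'$, under them.

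Those among them with $r\ge s_I$ satisfy
\[
\sinh\dist(z',P)=\frac{|h_J(z)-c|^2+s_I^2-r^2}{2rs_I}\le\frac{s_I}{2r}\le\frac12,
\]
so there are at most $\Lambda$ of them. The others are exactly the hemispheres of generations $I+1,\dots,J$ which have $\varphi(z)$ under them. By (\ref{Move}) and (\ref{Mesh}), each negative one of generation $j$ is counted in $\nu_j(\tau_j)$.

Suppose that $j<J$ and $\tau_j$ is covered. Then $h_j(z)=\sum t_ip_i$ is a convex combination of the centers $p_1,p_2,p_3$ of positive hemispheres of generation $j$, and
\[
\sum_it_i|h_j(z)-p_i|^2=\sum_{i<i'}t_it_{i'}|p_i-p_{i'}|^2\le\tfrac13\bigl(\tfrac53s_j\bigr)^2 .
\]
So $|h_j(z)-p_i|\le0.963\,s_j$ for some $i$, and $|h_J(z)-p_i|\le0.975\,s_j$. The height of $\varphi(z)$ is at most $0.011\,s_j$, so $\varphi(z)$ lies under this positive hemisphere. Altogether
\[
F(\varphi(z))-F(z')\ge(J-I-1)-J/4-\Lambda .
\]
Since $\dist(z,z')\le c_3+5I$, (\ref{Lip}) gives $F(\varphi(z))-F(z)\ge\frac34J-6\Lambda I-c_4\ge J/2$.

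By cellular approximation there is a map $\psi:Y\to Y$ within distance $1$ of $\varphi$. It moves points by at most a bounded distance $b$, and $F\circ\psi\ge F+1$. Thus $F$ is unbounded and $\xi\ne0$.

Let $\alpha:S^i\to\{F\ge t\}$ with $i\le1$. Extend it to $D^{i+1}\to X$ and move the extension by at most $1$ to a map $\beta:D^{i+1}\to Y$. For large $l$ the disc $\psi^l\beta$ lies in $\{F\ge t\}$. On $S^i$, the geodesic homotopies between consecutive members of the sequence $\alpha,\beta,\psi\beta,\dots,\psi^l\beta$ stay in $\{F\ge t-\Lambda(b+3)\}$, by (\ref{Lip}). Hence $\alpha$ extends to a disc in this set.
\end{proof}

\section{Proof of Theorem \ref{T2}}

We show that a given triangle rarely fails, then that one labelling is good for all triangles at once, and finally that for this labelling some run has no failure.

\begin{proposition}\label{Ann}
Fix $\sigma$ and the shifts at its vertices. The probability, over labels and choices, that $\sigma$ fails is at most $2^{-J}$.
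\end{proposition}

\begin{proof}
The relevant labels are independent, by Observations \ref{Level} and \ref{Local}. Fix a chain and an index $j$. Condition on the labels of the earlier generations and on the choices at the earlier steps. This determines $h_{j-1}$ on $\sigma$ and the earlier costs. Put
\[
a=\rho\Delta\,\mu(\Omega_{1.1})\ge\frac1{2d}\Bigl(\frac{110}{105}\Bigr)^d .
\]

The number of candidates for a vertex of $\tau_j$ is binomial with mean at least $a/2$. By Chebyshev's inequality it is less than $a/4$ with probability at most $8/a$.

Let $v,v'$ be two vertices of $\tau_j$. Take $h_{j-1}(v)$ as origin and $s_j$ as unit of length. By (\ref{Mesh}), the centers $c,c'$ of possible candidates for $v,v'$ satisfy $|c|,|c'|\le1.101$. Call the pair \emph{far} if $|c-c'|>5/3$. In that case $\langle c,c'\rangle<-0.176$, so
\[
|c'+c/7|^2<\tfrac{50}{49}\,1.101^2-\tfrac27\,0.176<1.09^2 .
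\]
Thus, given the first hyperplane of a far pair, the second lies in a translated and dilated copy of $\Omega_{1.09}$. The two hyperplanes are distinct, so both are positive with probability $\rho^2$. By Proposition \ref{Equi} the expected number of far pairs of candidates is at most $4a^2(109/110)^d$. When both vertices have at least $a/4$ candidates, a given pair is chosen with probability at most $16/a^2$. Therefore $\tau_j$ is not covered with probability at most
\[
24/a+192\,(109/110)^d\le e^{-900}.
\]

Now condition also on the set of positive hyperplanes of generation $j$ and on the choices at step $j$. This determines $h_j$. The remaining hyperplanes of generation $j$ are negative independently, with probability $\rho/(1-\rho)\le2\rho$. There are at most $3\cdot6^{40}$ vertices of $Y_{j+1}$ in $\tau_j$, so $\nu_j(\tau_j)$ is binomial with mean at most
\[
3\cdot6^{40}\cdot2\Delta\mu(\Omega')\cdot2\rho\le60\cdot6^{40}\,(102/105)^d\le e^{-900}.
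\]

It follows that the conditional expectation of $e^{300Z_j(\tau_j)}$ is at most $(1+e^{-600})\exp(e^{-600})\le2$. Hence the total cost of the chain reaches $J/4$ with probability at most $2^Je^{-75J}$. There are $6^{40J}$ chains, and $4\cdot6^{40}<e^{75}$.
\end{proof}

This estimate is too weak for a union bound over a fundamental domain of $\Gamma_L$. The shifts were introduced in order to amplify it. For a labelling $\ell$ let $Q_\sigma(\ell)$ be the probability, over runs, that $\sigma$ fails.

\begin{proposition}\label{Quen}
For $m=J^2$ one has $\mathbb E\,[Q_\sigma^{2m}]\le2e^{-\varepsilon J^3}$.
\end{proposition}

\begin{proof}
The left side is the probability that $\sigma$ fails in each of $2m$ independent runs which use the same random labelling. Say that two runs \emph{collide} if their triangles $h_I(\sigma)$ and $h_I'(\sigma)$ are at distance at most $4s_I=4\delta s_0$.

Given $h'_I$, a collision has probability at most $c_5\delta$. To see this, take a $\delta$-net of $O(\delta^{-2})$ points of $\sigma$ in barycentric coordinates. A collision gives net points $z,z'$ with $|h_I(z)-h'_I(z')|=O(\delta s_0)$. Some barycentric coordinate of $z$ is at least $1/3$. Given the other two shifts, this confines the shift at the corresponding vertex to $O(1)$ of its $\delta^{-d}$ values. The total probability is therefore $O(\delta^{d-4})$.

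Call a run \emph{fresh} if it collides with no earlier run. The probability that at least $m$ runs are not fresh is at most $2^{2m}(2mc_5\delta)^m$. Otherwise there are $m$ fresh runs. By Observation \ref{Local} they consult disjoint sets of labels, so given the shifts their failures are independent. Proposition \ref{Ann} gives
\[
\mathbb E\,[Q_\sigma^{2m}]\le(8mc_5\delta)^m+2^{-Jm}\le2e^{-\varepsilon Jm},
\]
because $\delta\le100^{-\varepsilon J}$.
\end{proof}

The construction refers to the point $\infty$, so $Q_\sigma$ is not constant on $\Gamma_L$-orbits of triangles. The next statement replaces this invariance.

\begin{proposition}\label{Count}
As $\sigma$ ranges over all triangles of $Y$, at most $e^{c_6J^2}$ distinct functions $\ell\mapsto Q_\sigma(\ell)$ occur.
\end{proposition}

\begin{proof}
There are $e^{O(J)}$ orbits of triangles under $\Gamma_L$, so it suffices to consider $\sigma=\gamma\sigma_0$ with $\sigma_0$ fixed and $\gamma\in\Gamma_L$. Let $\cP_0$ be the set of the $e^{O(J)}$ members of $\cP$ which meet the ball of radius $6J$ about a vertex of $\sigma_0$. Only hyperplanes in $\gamma\cP_0$ matter for $\sigma$, and $\ell(\gamma w)=\ell(w)$ for their normals.

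Regard the $(n+1)^2$ entries of $\gamma$ as real variables. The coordinates $x,y$ of the vertices of $\gamma\sigma_0$ are quotients of affine functions of these variables. So are the center and the signed radius of $(\gamma w)^\perp$, where the sign records whether $\gamma w$ points into the half-ball.

Let $v\in\sigma$ be a vertex of $Y_{j+1}$, and choose a chain with $v\in\tau_J$. In any run, for any labelling, $h_j(v)$ is a convex combination of the three shifted vertices of $\sigma$ and of at most $3J$ centers. As a formal expression it is determined by $v$, the chain, the three shifts, and the outcomes (a member of $\cP_0$, or ``no candidate'') at the vertices of the triangles of the chain. So there are $e^{O(J^2)}$ such expressions, each a rational function of $\gamma$ of degree $O(J)$.

The construction uses the following tests: which vertex of $\sigma$ is lowest, which normal points inwards, and the inequalities defining generations, candidates, covered triangles and $\nu_j$. After squaring and clearing denominators, all of them are decided by the signs of a fixed family of $e^{O(J^2)}$ polynomials of degree $O(J)$ in $\gamma$. Two elements $\gamma$ with the same signs give the same function $Q_{\gamma\sigma_0}$. Finally, $S$ polynomials of degree at most $b$ in a fixed number $l$ of real variables realize $O((Sb)^l)$ patterns of signs $+,0,-$, cf.\ \cite{PR}.
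\end{proof}

\noindent{\it Finalizing the proof.}
Choose $\Gamma$ inside the fundamental group of the given manifold. Let $b_0$ bound the number of triangles of $Y$ which meet a given one, and put $p_0=1/(4b_0)$. By Proposition \ref{Quen} and Markov's inequality,
\[
\mathbb P\,(Q_\sigma>p_0)\le2\,p_0^{-2J^2}e^{-\varepsilon J^3}.
\]
The labellings $\ell$ and $-\ell$ have the same distribution. By Proposition \ref{Count}, for large $J$ there is therefore a labelling with $Q_\sigma(\ell)\le p_0$ and $Q_\sigma(-\ell)\le p_0$ for every $\sigma$.

Fix this labelling. The number of candidates for a vertex is uniformly bounded, so a run can be encoded by independent variables with finitely many values, each attached to a point of $Y$. The failure of $\sigma$ depends on finitely many of them, all attached to points of $\sigma$. By the Lov\'asz local lemma \cite{AS}, any finite set of failures can be avoided simultaneously. By compactness all of them can. Proposition \ref{Push} gives $\xi\in\Sigma^2(\Gamma_L)$, and the same argument for $-\ell$ gives $-\xi\in\Sigma^2(\Gamma_L)$. \qed

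\section{Proof of Theorem \ref{T3}}

Put $A=\Z K$. By Observation \ref{Nov} there is an integer $D$ such that $\pm\xi$ are $\Z[1/D]$-acyclic. Let $\mathcal R$ be the finite set of rings consisting of $\Z[1/D]$ and the fields $\F_p$ with $p\mid D$. Then $K$ is of type $FP$ over every $R\in\mathcal R$.

\medskip
\noindent{\it Intermediate results}

\begin{proposition}\label{LG}
Let $E$ be a finite free $A$-complex concentrated in degrees $[a,b]$. Suppose that $R\otimes E$ is $r$-dominated over $RK$ for every $R\in\mathcal R$. Then $E$ is homotopy equivalent to a complex $B$ concentrated in degrees $[a,b]$, with $B_j$ free for $j<b$ and $B_b$ projective, in which the number of generators of each module is bounded in terms of $r$, $b-a$ and $\#\mathcal R$.
\end{proposition}

\begin{proof}
For $j=a,\dots,b$ we construct a free complex $B$ of bounded rank in degrees $[a,j-1]$ and a chain map $B\to E$ whose cone $T$ has no homology below degree $j$. For $j=a$ take $B=0$.

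Suppose this is done for $j$, and put $H=H_j(T)$. The complex $T$ is homotopy equivalent to a complex $T'$ of finitely generated projective modules in degrees $[j,b]$. So $H$ is a quotient of $T'_j$, and $H_j(R\otimes T')=R\otimes H$. By Observation \ref{Dom}, $R\otimes T'$ is $r'$-dominated with $r'=r+\operatorname{rank}B$. The degree $j$ module of the dominating complex maps onto $R\otimes H$. Hence $R\otimes H$ is generated by $r'$ elements, which may be taken from $H$.

Let $\overline H$ be the quotient of $H$ by the submodule generated by these elements, for all $R\in\mathcal R$. It is finitely generated and vanishes after inverting $D$, so it is annihilated by a power of $D$. Also $\overline H=p\overline H$ for every $p\mid D$. Thus $\overline H=0$, and $H$ is generated by $r'\cdot\#\mathcal R$ elements.

If $j<b$, represent these generators by cycles in $T_j=E_j\oplus B_{j-1}$. For each cycle add a free generator to $B$ in degree $j$; up to sign, the two components of the cycle prescribe its image in $E$ and its boundary. This kills $H_j(T)$ and completes the inductive step. If $j=b$, then $H$ is the module of cycles in $T_b$ and is isomorphic to the projective module $T'_b$. Adding $B_b=H$ in the same way makes the cone acyclic.
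\end{proof}

The module $B_b$ is stably free, but Proposition \ref{LG} does not bound the stabilization needed to make it free. The bound comes from considering all $m$ together.

\begin{proposition}\label{Free}
Let $0=E^0\subset E^1\subset\cdots$ be finite free $A$-complexes in degrees $[a,b]$, $a<b$. Suppose that each $E^{m+1}/E^m$ is free of rank at most $r$, and that each $R\otimes E^m$, $R\in\mathcal R$, is $r$-dominated. Then the $E^m$ are homotopy equivalent to free complexes in degrees $[a,b]$ whose ranks are bounded independently of $m$.
\end{proposition}

\begin{proof}
Let $B^m\simeq E^m$ be given by Proposition \ref{LG}, with $B^0=0$, and put $P_m=B^m_b$. The inclusion induces a map $B^m\to B^{m+1}$ whose cone is homotopy equivalent to $E^{m+1}/E^m$. The cone of this equivalence is contractible, so its even and odd parts are isomorphic. Therefore
\[
P_m\oplus A^{\alpha}\cong P_{m+1}\oplus A^{\beta}
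\]
with $\alpha,\beta\le c$, where $c$ does not depend on $m$. Let $\rho_m$ be the rank of the free abelian group $\Z\otimes_AP_m$. We may assume that $\rho_m\le c$ for all $m$, and we have $\rho_m+\alpha=\rho_{m+1}+\beta$. Adding $A^{2c-\rho_m-\alpha}$ to both sides gives
\[
P_m\oplus A^{2c-\rho_m}\cong P_{m+1}\oplus A^{2c-\rho_{m+1}}.
\]
Since $P_0=0$, all these modules are isomorphic to $A^{2c}$. It remains to add to $B^m$ the identity map of $A^{2c-\rho_m}$, placed in degrees $b$ and $b-1$.
\end{proof}

\noindent{\it Finalizing the proof}

Let $\overline M$ be the infinite cyclic cover of $M$ and $t$ the generating deck transformation. Since $K$ is finitely presented and $n\ge6$, the class $\xi$ is dual to a closed connected two-sided hypersurface $V$ for which $\pi_1V\to K$ is an isomorphism. This is the first step in the proof of Farrell's fibering theorem \cite{Fa}; it consists in exchanging $1$- and $2$-handles and uses only the finite presentation of $K$.

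A lift of $V$ divides $\overline M$ into two halves $\overline M^-$ and $\overline M^+$, with $\overline M^-\subset t\overline M^-$. Let $W_m$ be the cobordism between $V$ and $t^mV$. By van Kampen's theorem all these spaces have fundamental group $K$. The cobordism $W_1$ has a handle decomposition with indices in $[2,n-2]$, cf.\ \cite{Ke}. Stacking $m$ copies of it gives a handle decomposition of $W_m$ relative to $V$, with chain complex $E^m$ over $A$. We have $E^m\subset E^{m+1}$, and the quotient is free of the same rank as $E^1$.

Let $R\in\mathcal R$, and write $C(\,\cdot\,)$ for cellular chains with coefficients in $RK$. The complex $C(\overline M)$ is a free resolution of $R$, so it is finitely dominated. The exact sequence
\[
0\to C(V)\to C(\overline M^-)\oplus C(\overline M^+)\to C(\overline M)\to0
\]
and Observation \ref{Dom} show that $C(\overline M^-)$ is $r$-dominated for some $r$. The complex $C(t^m\overline M^-)$ is obtained from it by twisting with an automorphism of $K$, so it is $r$-dominated as well. By excision, $R\otimes E^m$ is homotopy equivalent to the cone of $C(\overline M^-)\to C(t^m\overline M^-)$. Hence it is $2r$-dominated for every $m$.

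By Proposition \ref{Free}, $E^m$ is homotopy equivalent to a free complex in degrees $[2,n-2]$ of rank at most a constant $C_0$. By Proposition \ref{Real} in the Appendix, the cobordism $W_m$ carries a Morse function with at most $C_0$ critical points. Gluing its two ends gives a Morse map $M_m\to\mathbb S^1$ in the class $\xi_m$, so
\[
\Mo(M_m,\xi_m)\le C_0 .
\]
Finally, $M_m$ is obtained from $V\times[0,1]$ by attaching $W_m$ along one end and then a second copy of $V\times[0,1]$ along both of its ends. Each copy of $V\times[0,1]$ requires $\Mo(V)$ handles. Hence $\Mo(M_m)\le C_0+2\Mo(V)$. \qed

\section{Proof of Theorem \ref{T1} and Observation \ref{O}}

\noindent{\it Proof of Theorem \ref{T1}.}
By Theorem \ref{T2} some subgroup $G\subset\pi_1N$ of finite index carries a class $\xi$ with $\pm\xi\in\Sigma^2(G)$. Passing to a smaller subgroup we may assume that $G$ is RFRS.

Each of the conditions ``$\pm\xi\in\Sigma^2$'' and ``$\pm\xi$ are $R$-acyclic'' is open and survives passage to subgroups of finite index. Suppose that $\xi$ satisfies finitely many such conditions, and let $\kappa$ be a field. By Theorems \ref{Chen} and \ref{KF}, after passing to a subgroup of finite index and perturbing $\xi$, we can keep these conditions and make $\pm\xi$ also $\kappa$-acyclic.

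We do this first for $\kappa=\Q$. By Observation \ref{Nov} the classes $\pm\xi$ are then $\Z[1/D]$-acyclic for some $D$. Keeping this condition too, we repeat the step for the finitely many fields $\F_p$ with $p\mid D$. (The treatment of all fields at once is modelled on \cite{FIK}.) Finally we perturb $\xi$ to a rational class and rescale it to a primitive integral one.

We obtain a finite cover $M$ and a class $\xi$ with finitely presented kernel $K$, such that $\pm\xi$ are $\kappa$-acyclic for every prime field $\kappa$. Since $K$ is a torsion-free subgroup of a hyperbolic group, $\Wh(K)=0$ by \cite{BLR}. Theorem \ref{T3} applies. \qed

\medskip
\noindent{\it Proof of Observation \ref{O}.}
The form $x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$ over $\Q(\sqrt2)$ provides a manifold $N$ as in Theorem \ref{T1}. The covers $M_m$ have distinct volumes, so by Mostow rigidity they are pairwise non homotopy equivalent. For even $n\ge4$ the number of handles is at least $|\chi|$, which is proportional to the volume, and only finitely many closed hyperbolic $n$-manifolds have volume below a given bound \cite{Wa}. \qed

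\section{Appendix (Realization of chain complexes by handles)}

The following statement is well known. We derive it from the handle moves used in the proof of the $s$-cobordism theorem, cf.\ \cite{Ke} and \cite[Chapter 1]{Lu}.

\begin{proposition}\label{Real}
Let $(W;V,V')$ be a compact smooth cobordism of dimension $n\ge6$, with $W$, $V$, $V'$ connected and both inclusions inducing isomorphisms onto $K=\pi_1W$. Suppose that $\Wh(K)=0$. Let $E$ be the $\Z K$-complex of a handle decomposition relative to $V$ with indices in $[2,n-2]$. If $E$ is homotopy equivalent to a finite free complex $B$ in the same range of degrees, then $W$ has a handle decomposition relative to $V$ with $\operatorname{rank}B$ handles.
\end{proposition}

\begin{proof}
Call a complex \emph{trivial} if it is a finite sum of copies of the identity map of $\Z K$, placed in degrees $j$ and $j-1$ with $3\le j\le n-2$.

Adding a trivial complex $T$ to $E$, we can make the equivalence $E\oplus T\to B$ surjective in all degrees above $2$. It is then surjective in degree $2$ as well, being surjective on boundaries and on homology. Its kernel is contractible, so it splits off. This kernel is a sum of identity maps of stably free modules, and it becomes trivial after enlarging $T$. Thus $E\oplus T\cong B\oplus T'$ with $T$ and $T'$ trivial.

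Since $\Wh(K)=0$, after enlarging $T$ and $T'$ once more, this isomorphism is given in each degree by a product of elementary matrices and of diagonal matrices with entries in $\pm K$. We realize $T$ by creating cancelling pairs of handles. We realize the matrices by handle slides and by changing lifts and orientations. The based handle complex is now $B\oplus T'$.

Each summand of $T'$ corresponds to two handles, of indices $j$ and $j-1$ with $2\le j-1\le n-3$, the first having the second as its algebraic boundary. The Whitney trick applies in this range, because both inclusions are isomorphisms on fundamental groups, so the two handles can be cancelled. The other summands are not affected. After all these cancellations the handle complex is $B$.
\end{proof}

\end{document}
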